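\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\newcommand\matR{{\mathbb{R}}}
\newcommand\matZ{{\mathbb{Z}}}
\newcommand\matE{{\mathbb{E}}}
\newcommand\calT{{\mathcal T}}
\newcommand\gots{{\mathfrak s}}
\newcommand{\crn}{{\rm crn}}
\newcommand{\deffont}[1]{{\textit{\textbf{#1}}}}

\begin{document}

\title{A sharp lower bound for the complexity\\ of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Pervova and Petronio defined a complexity $c$ for links and
bounded it from below, for prime alternating knots, in terms of the
logarithm of the crossing number. We prove that
$c(L)\geqslant\frac13\crn(L)$ for every alternating link $L$. The
constant is optimal: equality holds precisely when $L$ is built from
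trefoils and unknots by connected sums and split unions. For prime
alternating knots we also prove that $c>\frac4{11}\crn-1$. The proof
compares two estimates for the Heegaard Floer correction terms of the
branched double cover, one coming from a diagram and one from a
triangulation.
\end{abstract}

\section*{Introduction}

A link $L\subset S^3$ can be described by a diagram, or by a
triangulation of $S^3$ in which it is a union of edges. The first
description leads to the crossing number $\crn(L)$, and the second one
to the complexity $c(L)$ of Pervova and Petronio~\cite{PP}. The latter
is defined through spines, and it has the following properties:
\begin{itemize}
\item[(1)] It is additive under split union and connected
sum~\cite[Theorems 4.7 and 4.8]{PP};
\item[(2)] It vanishes on the unknot, and for a non-trivial prime
non-split link it is the least number of tetrahedra in a triangulation
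as above~\cite[Theorem 1.2 and Corollary 1.3]{PP}.
\end{itemize}
The two measures are compared in~\cite[Theorem 5.5]{PP}, according to
which a prime alternating knot $K$ satisfies
$$\log_5(\crn(K))-1<c(K)<4\crn(K)+2.$$

Better lower bounds have appeared in special cases. Hyperbolic volume
gives one that is linear in the twist number~\cite{La,PP}, but it does
not detect the lengths of the twists. The theorem of Lackenby and
Purcell on lens spaces~\cite{LP} gives a bound linear in $\crn$ for
$2$-bridge links, with a non-sharp constant, and the computations
of~\cite{JRT,HS} apply to certain $(2,n)$ torus links.

Our main results are these:
\begin{itemize}
\item Every alternating link, prime or not, satisfies
$c(L)\geqslant\frac13\crn(L)$. Equality holds exactly for the links
built from trefoils and unknots, hence for knots of arbitrarily large
crossing number (Theorem~\ref{main:thm});
\item Every prime alternating knot satisfies
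$c(K)>\frac4{11}\crn(K)-1$ (Theorem~\ref{prime:thm});
\item Similar explicit bounds hold for the Matveev complexity of the
branched double cover (Theorem~\ref{cover:thm}).
\end{itemize}
We do not claim that the second bound is sharp. The $(2,2k+1)$ torus
knot has complexity at most $k$, see~\cite{LS}, so the best slope for
\emph{prime} alternating knots lies between $\frac4{11}$ and $\frac12$.
We expect it to be $\frac12$, but we have not proved this.

The idea of bounding complexity through surfaces dual to cohomology
classes with finite coefficients is due to Jaco, Rubinstein and
Tillmann~\cite{JRT} for $\matZ/2$. Hobkirk~\cite{Ho} and Hobkirk and
Spreer~\cite{HS} extended it to folded surfaces for $\matZ/p$. We
construct folded surfaces whose singular set is a single knot, so that
the rational genus bound of Ni and Wu~\cite{NW} applies, and we then
average over cohomology classes.

\section{Correction terms of alternating links}

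In this section we associate to each crossing a homology class in the
branched double cover, and we use these classes to estimate correction
terms.

\paragraph{Notation}
For $x\in\matR/\matZ$ let $\|x\|$ be the distance from $x$ to $0$, and
set $B(x)=\|x\|-\|x\|^2$. A \deffont{character} of a rational homology
sphere $V$ is a homomorphism $\varphi:H_1(V)\to\matR/\matZ$. The
Bockstein map $\beta$ identifies the group of characters with
$H^2(V;\matZ)$. Writing $d$ for the Ozsv\'ath--Szab\'o correction term,
we define
$$D(\varphi)=\max_{\gots\in{\rm Spin}^c(V)}
\left|d(V,\gots+\beta\varphi)-d(V,\gots)\right|.$$

\paragraph{Flows and tensions}
We call a link \deffont{basic} if it has a connected, reduced, prime
alternating diagram with $N\geqslant2$ crossings. Such a link is prime
and non-split~\cite{Me}, its crossing number is
$N$~\cite[Chapter~5]{Li}, and its branched double cover $V$ is an
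irreducible~\cite{KT} rational homology sphere. The Tait graph $\Gamma$
of the diagram has $N$ edges and no loops, bridges or cut vertices. The
order of $H_1(V)$ is the number of spanning trees of $\Gamma$, which is
at least $N$.

Orient the edges of $\Gamma$ and view them as an orthonormal basis of
$\matR^N$. This space is the orthogonal sum of the space $F$ of flows
and the space $C$ of tensions (coboundaries of functions on the
vertices). We write $y=y_F+y_C$ accordingly. The lattice
$\Lambda=F\cap\matZ^N$ is the Goeritz lattice. Its dual is the
projection of $\matZ^N$ to $F$, and its characteristic covectors are
the vectors $2\varepsilon_F$ with $\varepsilon\in(\frac12+\matZ)^N$. In
this language, borrowed from Greene~\cite{Gr}, the formula of Ozsv\'ath
and Szab\'o~\cite[Theorem 3.4]{OS} reads as follows:

\begin{thm}\label{OS:thm}
There are an epimorphism $\matZ^N\ni m\mapsto[m]\in H^2(V;\matZ)$ with
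kernel $\{m:m_F\in\Lambda\}$ and a surjection
$\gots:(\frac12+\matZ)^N\to{\rm Spin}^c(V)$ such that
$\gots(\varepsilon+m)=\gots(\varepsilon)+[m]$ and, for one orientation
of $V$,
$$d(V,\gots(\varepsilon))=\delta(\varepsilon)-\tfrac14\dim F,\qquad
\mbox{where}\quad
\delta(\varepsilon)=\min_{z\in\Lambda}|\varepsilon_F-z|^2.$$
\end{thm}

For an edge $\gamma$ of $\Gamma$, the number
$\langle m_C,\gamma\rangle$ modulo $1$ depends only on $[m]$. So there
is a unique $h_\gamma\in H_1(V)$ such that
$\varphi(h_\gamma)\equiv\langle m_C,\gamma\rangle$ whenever
$\beta\varphi=[m]$.

\begin{prop}\label{lower:prop}
Every character satisfies
$D(\varphi)\geqslant\sum_\gamma B(\varphi(h_\gamma))$.
\end{prop}

\begin{proof}
Let $\beta\varphi=[m]$ and choose $\varepsilon$ so that
$y=\varepsilon-m_C$ lies in $[-\frac12,\frac12]^N$. Then
$B(\varphi(h_\gamma))=\frac14-\langle y,\gamma\rangle^2$ and
$\delta(\varepsilon)\leqslant|y_F|^2$. For $z\in\Lambda$ the vector
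$\varepsilon-m-z$ lies in $(\frac12+\matZ)^N$, so its squared norm is
at least $N/4$, and its projection to $C$ is $y_C$. Hence
$\delta(\varepsilon-m)\geqslant N/4-|y_C|^2$, and
$\delta(\varepsilon-m)-\delta(\varepsilon)\geqslant N/4-|y|^2$.
\end{proof}

\paragraph{Detecting all the crossings}
The first of the next two lemmas is in the spirit of the
Kauffman--Harary conjecture on Fox colourings, proved in~\cite{MS}.

\begin{lemma}\label{two:lem}
There are two characters such that no $h_\gamma$ is killed by both.
\end{lemma}

\begin{proof}
The vectors $\varepsilon-m_C$ form a coset of the lattice generated by
all the $\gamma_F$ and $\gamma_C$. Let $y$ be a shortest one. Then
$y'=y_C-y_F$ is in the same coset, because $2y_F=(2\varepsilon)_F$.
Since $\gamma$ is neither a loop nor a bridge, both $|\gamma_C|$ and
$|\gamma_F|$ are less than $1$. Minimality of $y$ gives
$$|\langle y_C,\gamma\rangle|\leqslant\tfrac12|\gamma_C|^2<\tfrac12,
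\qquad
|\langle y_F,\gamma\rangle|\leqslant\tfrac12|\gamma_F|^2<\tfrac12.$$
So one of $\langle y,\gamma\rangle$ and $\langle y',\gamma\rangle$ lies
in $(-\frac12,\frac12)$. Writing $y=\varepsilon-m_C$ and
$y'=\varepsilon'-m'_C$, we can take the characters $\beta^{-1}[m]$ and
$\beta^{-1}[m']$.
\end{proof}

\begin{lemma}\label{order:lem}
If $N\geqslant4$ then each $h_\gamma$ has order at least $4$.
\end{lemma}

\begin{proof}
Suppose $h_\gamma$ has order $o\leqslant3$. Then $a=o\gamma_C$ and
$b=o\gamma_F$ are integral. Their $\gamma$-coordinates are positive
with sum $o$, and their other coordinates are opposite. From
$\langle a,b\rangle=0$ we get
$\sum_{\gamma'\neq\gamma}a_{\gamma'}^2=a_\gamma b_\gamma\leqslant2$.
The common support $\Gamma'$ of $a$ and $b$ thus has at most three
edges. Being the support of a flow, it is a triangle or a set of
parallel edges. So a potential for $a$ is injective on the vertices of
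$\Gamma'$, and it is constant along every edge outside $\Gamma'$. But
$\Gamma\neq\Gamma'$ has no loops or cut vertices, so some path of edges
outside $\Gamma'$ joins two distinct vertices of $\Gamma'$, a
contradiction.
\end{proof}

\section{Correction terms and triangulations}

We now bound $D$ from above. Let $\calT$ be a one-vertex triangulation
of a rational homology sphere $V$, and let $\varphi$ be a character. We
will use the following result of Ni and Wu~\cite[Theorem 1.1]{NW},
applied to both orientations of the knot:

\begin{thm}\label{NW:thm}
Let $J\subset V$ be a knot Poincar\'e dual to $\pm\beta\varphi$. Let
$S$ be a connected oriented surface properly embedded in its exterior,
whose boundary consists of coherently oriented parallel curves meeting
a meridian $p\geqslant1$ times in total. Then
$D(\varphi)\leqslant1-\chi(S)/p$.
\end{thm}

\paragraph{The width of a simplex}
The corners of a simplex $\sigma$ of $\calT$ can be placed on
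$\matR/\matZ$, uniquely up to rotation, so that the difference along
each oriented edge $e$ is $\varphi(e)$. The \deffont{width}
$\ell(\sigma)$ is the minimum of $\frac12$ and the length of a shortest
arc containing these points. Thus $\ell(e)=\|\varphi(e)\|$, the width
of a face is half the sum of the widths of its sides, and the width of
a tetrahedron is the largest width of its faces.

\begin{prop}\label{upper:prop}
Let $T$ be a set of faces forming a spanning tree of the graph dual to
$\calT$. Summing over tetrahedra $\Delta$, faces $f$ and edges $e$, one
has
$$D(\varphi)\leqslant\sum_\Delta\ell(\Delta)+\sum_f\ell(f)
-2\sum_{f\in T}\ell(f)-\sum_e\ell(e).$$
\end{prop}

\begin{proof}
Fix $p\geqslant1$ with $p\varphi=0$. We construct an oriented link $J$
and a compact oriented surface $S$, with interior embedded in
$V\setminus J$, having $p$ sheets that meet along $J$ like the pages of
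a book and all induce its orientation. By $\chi(S)$ we mean the Euler
characteristic of the abstract surface.

\medskip\noindent\textsc{Step 1: the joining move.}
Suppose a bigon has its two vertices on $J$ and otherwise meets $S$ in
$w\geqslant0$ arcs running from one vertex to the other. A ball
neighbourhood of it meets $J$ in two arcs. It meets $S$ in $w$ discs
running between these arcs and in $p-w$ further discs along each of
them. On the boundary of the ball we see four points, joined cyclically
by bundles of $w$, $p-w$, $w$, $p-w$ arcs. Exchanging the roles of the
two pairs of opposite bundles gives a second filling of this pattern,
with $p+w$ discs in place of $2p-w$. This move increases $-\chi(S)$ by
$p-2w$ and preserves $[J]$. If the two arcs belong to distinct
components of $J$, it merges them.

\medskip\noindent\textsc{Step 2: the local pieces.}
Choose an integral $1$-cochain $x$ with $x/p\equiv\varphi$ and
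$|x|\leqslant p/2$. Its coboundary takes the values $0,\pm p$, and we
call a face \emph{singular} if the value is not $0$. Mark $|x(e)|$
points on each edge $e$, co-oriented by the sign of $x(e)$. In a
non-singular face $f$ join these points by $p\ell(f)$ level arcs of an
affine function. In a singular face there are $p$ points, all of the
same sign, and we join them to the centre. A tetrahedron $\Delta$ has
$2j$ singular faces, with $j\in\{0,1,2\}$.
\begin{itemize}
\item If $j=0$, the arcs bound a stack of $p\ell(\Delta)$ level discs
of an affine function. Make a hole in the middle of each, and attach
the inner boundaries of these annuli to one small circle, which is
$J\cap\Delta$. Span this circle by $p-p\ell(\Delta)$ further discs.
\item If $j=1$, number the corners so that
$x_{01}+x_{12}+x_{20}=x_{01}+x_{13}+x_{30}=p$ and $x_{23}\geqslant0$.
Then $x_{01},x_{12},x_{23},x_{30}$ are non-negative with sum $p$, while
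$x_{13}=x_{12}+x_{23}$ and $x_{20}=x_{23}+x_{30}$. Let $J\cap\Delta$ be
an arc between the centres of $012$ and $013$. Attach to it four
families of $x_{01},x_{12},x_{23},x_{30}$ discs, meeting respectively
the edges $\{01\}$, $\{12,13\}$, $\{13,23,20\}$, $\{20,30\}$. (These
are the preimages of the rays from $0$ under an affine map of $\Delta$
onto a convex quadrilateral $0123$, with $0$ inside the images of both
singular faces.)
\item If $j=2$, then $x=p/2$ along a cycle of four edges and $x=0$ on
the other two. We fill $\Delta$ as in Step 1, with $w=p/2$.
\end{itemize}
The link $J$ is dual to the coboundary of $x/p$, hence to
$\pm\beta\varphi$. In all three cases the pieces in $\Delta$ have total
Euler characteristic $p(1-\ell(\Delta)+j/2)$. A face $f$ contains
$p\ell(f)$ arcs, plus $p/2$ more if it is singular. The sum of the
$j$'s is the number of singular faces, so
$$\chi(S)/p=\sum_\Delta(1-\ell(\Delta))-\sum_f\ell(f)+\sum_e\ell(e).$$

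\noindent\textsc{Step 3: making $J$ connected.}
In each non-singular face $f\in T$ take a segment crossing each of its
$p\ell(f)$ arcs once. Cone it, along the sheets it meets, to a point of
$J$ in each of the two adjacent tetrahedra. This gives a bigon with
$w=p\ell(f)$. The bigons can be taken disjoint. Indeed for $j=0$ the
segments can be viewed as disjoint vertical segments on the side of the
stack, and we cone them radially. For $j=1$ only the third family of
discs meets both non-singular faces, and we order the two cone points
along $J$ as these discs prescribe.

Consider the bigons one at a time, and perform the move of Step 1
whenever it merges two components. This increases $-\chi(S)/p$ by
$1-2\ell(f)$, a quantity which is always non-negative. Do the same, at
no cost, inside the tetrahedra with $j=2$. Since $J$ already crosses
each singular face and $T$ is a spanning tree, we end up with a knot.
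As $T$ has one element fewer than there are tetrahedra, $1-\chi(S)/p$
is now at most the right-hand side of the statement. Every local piece
touches $J$, so $S$ has no closed components. We conclude by applying
Theorem~\ref{NW:thm} to each component of $S$ and taking the weighted
mean.
\end{proof}

\section{Averaging over characters}

We call a non-trivial finite abelian group $G$ \deffont{admissible} if
its odd part is generated by two elements. We then embed this odd part
in $(\matZ/q)^2$ with $q$ odd, and we define a random character
$\varphi$ of $G$ as follows. On the odd part it is
$h\mapsto\langle\omega,h\rangle/q$, with $\omega$ uniformly distributed
among the elements of order $q$ in $(\matZ/q)^2$. On the $2$-primary
part it is an independent, uniformly distributed character. We denote
the expectation by $\matE$.

\begin{lemma}\label{mean:lem}
Let $h\in G$ have order $o$. Then $\matE B(\varphi(h))$ equals
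$\frac16(1-o^{-2})$ if $o$ is a power of $2$ (including $o=1$), and
$\frac16$ otherwise. If $h\neq0$ then $\matE\|\varphi(h)\|=\frac14$.
\end{lemma}

\begin{proof}
The mean of $1-6B$ on the subgroup of order $u$ of $\matR/\matZ$ is
$u^{-2}$. For $b\mid q$ the subgroup $b(\matZ/q)^2$ has index $b^2$,
and for $\omega$ uniform in it $\varphi(h)$ is uniform in the subgroup
of order $o/\gcd(o,b)$. M\"obius inversion then gives
$$\matE\bigl(1-6B(\varphi(h))\bigr)
=\frac1{o^2}\prod_{b\mid q,\ b\ {\rm prime}}
\frac{1-\gcd(o,b)^2b^{-2}}{1-b^{-2}},$$
which is the first assertion. The second one follows from the identity
$\|x\|=2B(x)-\frac12B(2x)$.
\end{proof}

From now on we set $\nu=10$ if $|G|$ is odd and $\nu=11$ otherwise. For
$A\subset G$ let $\lambda(A)$ be $48$ times the expected width of the
set $\varphi(A)$. By Lemma~\ref{mean:lem} we have $\lambda(A)=0,12,18$
when $|A|=1,2,3$ respectively. We call $\{v_0,v_1,v_2,v_3\}$ a
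\deffont{parallelogram} if $v_0+v_1=v_2+v_3$ for some numbering.

\begin{lemma}\label{four:lem}
If $|A|=4$ then $\lambda(A)\leqslant12+\nu$. If moreover $|G|$ is odd
then $\lambda(A)\geqslant20$, with equality for parallelograms.
\end{lemma}

\begin{proof}
Let $g_1,g_2,g_3$ be the three elements $v_0+v_i-v_j-v_k$, and let $M$
be the median of the three numbers $\|\varphi(g_i)\|$. We claim that
the width $\ell$ of $\varphi(A)$ satisfies $4\ell=\Sigma+M$, where
$\Sigma=\sum_{i<j}\|\varphi(v_i-v_j)\|$. Let $a,b,c,d$ be the
consecutive gaps between the four points, with $d$ the largest. The
three numbers are then $\|a-c\|$, $\|a+c\|$, $\|b-d\|$. If
$d\geqslant\frac12$ we have $\ell=a+b+c$, $\Sigma=3a+4b+3c$ and
$M=a+c$. Otherwise $\ell=\frac12$, $M=\max\{|a-c|,|b-d|\}$ and
$\Sigma=2-M$. This proves the claim, so $\lambda(A)=18+12\,\matE M$.

Next, one checks directly that
$$\max\{\|x\|,\|y\|\}=\tfrac12B(x+y)+\tfrac12B(x-y)+\|x\|^2+\|y\|^2.$$
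By Lemma~\ref{mean:lem}, for $h\neq0$ the mean of $\|\varphi(h)\|^2$ is
at most $\frac18$, and it is $\frac1{12}$ if $|G|$ is odd. Since $M$
lies between the minimum and the maximum of any two of the three
numbers, we get $\matE M\leqslant\frac5{12}$ in general and
$\matE M\leqslant\frac13$ for odd $|G|$. This is the upper bound.

If $|G|$ is odd then $g_i\pm g_j\neq0$ for $i\neq j$, since it is twice
a difference of distinct elements of $A$. So we may assume
$g_2,g_3\neq0$. The maximum of $\|\varphi(g_2)\|$ and
$\|\varphi(g_3)\|$ then has mean $\frac13$, and their minimum has mean
$\frac16$. Thus $\matE M\geqslant\frac16$, with equality if $g_1=0$.
\end{proof}

\section{Null edges in minimal triangulations}

In this section $V$ is an irreducible rational homology sphere with
$n=c(V)\geqslant3$, and $G$ is an admissible quotient of $H_1(V)$. We
set $U=48\,\matE D(\varphi)$, and our aim is to prove:

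\begin{thm}\label{average:thm}
One has $U\leqslant11n+24$. If $|G|$ is odd then $U\leqslant11n+15$,
and if in addition $|G|>3$ and $n\geqslant10$ then $U<12n$.
\end{thm}

\paragraph{Minimal triangulations}
The manifold $V$ has triangulations with $n$ tetrahedra. Each of them
has one vertex and the following properties, see~\cite{Ma}
and~\cite[Section 2]{Bu}:
\begin{itemize}
\item[(M1)] Every edge has degree at least $3$, and an edge of degree
$3$ does not lie in three distinct tetrahedra;
\item[(M2)] No face $ABC$ has $AC=BC$ as oriented edges;
\item[(M3)] No two distinct faces are bounded by the same three
distinct oriented edges in the same cyclic order.
\end{itemize}
There are only two cyclic orders on three objects. So by (M3) a chain
made of three distinct edges is the boundary of at most two faces.

\paragraph{Blocks and lone tetrahedra}
Label the corners of each simplex by elements of $G$, up to
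translation, so that the differences are the classes of the edges. An
edge is \deffont{null} if its class in $G$ is $0$. A face is
\deffont{big}, \deffont{small} or \deffont{null} if it has $3$, $2$ or
$1$ distinct labels. A small face can be labelled $0,0,u$, and we call
$u$ its \deffont{height}. A tetrahedron has type $1111$, $211$, $22$,
$31$ or $4$, according to the multiplicities of its labels.

Joining the tetrahedra of types $1111$ and $211$ across big faces, we
get connected sets that we call \deffont{blocks}. A tetrahedron of type
$211$ is \deffont{lone} if it is the only one of this type in its
block.

\begin{lemma}\label{torus:lem}
Suppose that the faces $ABC$ and $ABD$ of a tetrahedron form the
boundary of a union of tetrahedra, and that $C$ and $D$ have distinct
labels. Then $BC=DA$ and $CA=BD$ as oriented edges.

In particular, the small faces of a lone tetrahedron have heights $u$
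and $-u\neq u$, and they form a torus with three distinct edges. Two
lone tetrahedra are never consecutive around a null edge.
\end{lemma}

\begin{proof}
Taking boundaries gives $BC+CA=BD+DA$ as $1$-chains. Both sides are
non-zero by (M2), and $BC\neq BD$ because of the labels, whence the
first assertion. It applies to the small faces of a lone tetrahedron,
which bound its block. Their two non-null edges are distinct by (M2)
and because $u\neq-u$. By (M1), two consecutive lone tetrahedra would
give three distinct faces with the same boundary, against (M3).
\end{proof}

The \deffont{reduced degree} of a null edge is its degree minus the
number of lone tetrahedra around it. We call a triangulation
\deffont{exceptional} if it has just one null edge and consists of two
blocks, each containing a lone tetrahedron, and one tetrahedron of type
$22$.

\begin{lemma}\label{degree:lem}
There is a triangulation of $V$ with $n$ tetrahedra which either is
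exceptional or has all its null edges of reduced degree at least $3$.
\end{lemma}

\begin{proof}
Minimize first the number of null edges, and then the number of lone
tetrahedra. Suppose a null edge $AB$ has reduced degree at most $2$. By
(M1) and Lemma~\ref{torus:lem}, it has degree $3$ with one lone
tetrahedron, or degree $4$ with two opposite lone tetrahedra.

In the first case the other two incidences belong to one tetrahedron,
by (M1). It has at least two null edges and has faces of heights $u$
and $-u$, so it has type $22$. In this type the two faces at a null
edge have equal heights. The third face around $AB$ would then have
both heights $u$ and $-u$, which is absurd.

In the second case, if the other two incidences belong to one
tetrahedron, then all its faces are glued to the lone ones and the
triangulation is exceptional. Otherwise the four tetrahedra form an
octahedron. Give $A,B$ the label $0$ and let $C,D,C',D'$ be the
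equator, with $ABCD$ and $ABC'D'$ lone. Its labels are $u,-u,v,-v$.
Retriangulate the octahedron around the axis $CC'$. If $u\neq v$, this
removes a null edge. If $u=v$, the number of null edges is unchanged
and the four new tetrahedra have type $211$. All degrees in the dual
graph of a block are even, so the rest of the old block of $ABCD$
connects the faces $ACD$ and $BCD$ (possibly they are glued to each
other). Hence $CC'AD$ and $CC'BD$ lie in one block, and likewise so do
$CC'AD'$ and $CC'BD'$. The number of lone tetrahedra has therefore
decreased. Either way we have a contradiction.
\end{proof}

We fix such a triangulation for the rest of the section.

\paragraph{Clusters}
Joining the tetrahedra not of type $4$ across big and small faces, we
get connected sets that we call \deffont{clusters}. Each non-null edge
is surrounded by tetrahedra of a single cluster. For a cluster $Y$, let
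$n_Y$ be its number of tetrahedra, $n_{1111},\ldots,n_{31}$ the numbers
of each type, and $k$ the number of blocks. Let $a$ and $z$ be the
numbers of non-null and null edges in the subcomplex $|Y|$ formed by
its closed tetrahedra.

Choose a spanning tree $T$ that contains a spanning tree of each block
and of each cluster. Within $Y$ it has $n_Y-1$ faces, of which
$n_{1111}+n_{211}-k$ are big and the others are small. Averaging
Proposition~\ref{upper:prop} and using the values of $\lambda$, we get
$U\leqslant\sum_YU_Y$, where
$$U_Y=(12+\nu)n_{1111}+12n_{211}+12n_{22}+6n_{31}+12k+24-12a.$$

To estimate $a$, consider a proper set $Z$ of tetrahedra, connected in
the dual graph. Let $Z^*$ be the union of the cells dual to the
simplices that lie in no tetrahedron outside $Z$. Both $Z^*$ and its
complement are connected and $b_1(V)=0$. So a regular neighbourhood of
$Z^*$ has connected boundary, of genus $1-\chi(Z^*)$. In particular
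$\chi(Z^*)\leqslant1$. If $Z$ is the block of a lone tetrahedron, this
boundary contains a punctured torus, so $\chi(Z^*)\leqslant0$.

Let $Z$ now range over the components of the dual graph with $Y$
removed, and let $r$ be the number of those with $\chi(Z^*)=1$. For
such a $Z$ the neighbourhood of $Z^*$ is a ball, since $V$ is
irreducible and the other side contains a non-null edge. Then $Z$
contains no cluster: restricting the edge classes to that cluster would
give a non-zero element of $H^1(V;G)$ vanishing outside a ball. So $Z$
consists of tetrahedra of type $4$ and is adjacent to $Y$ only, whence
\begin{equation}\label{sum:eq}
\sum_Y(n_Y+r)\leqslant n.
\end{equation}
Call a face \deffont{outer} if it has $Y$ on exactly one side, and let
$t$ be the number of outer faces. They are null faces of distinct
tetrahedra of type $31$. Since the dual graph is $4$-regular, $t$ is
even and $r\leqslant t/2$. From $\chi(V)=0$ we get
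$$1-a-z+n_Y+t/2=\chi(|Y|)=\sum_Z\chi(Z^*)\leqslant r,$$
and therefore
\begin{equation}\label{cluster:eq}
U_Y\leqslant\nu n_{1111}-6n_{31}+12k+12z+12+12r-6t.
\end{equation}

\begin{prop}\label{cluster:prop}
Suppose that null edges exist and all have reduced degree at least $3$.
Then $U_Y\leqslant11(n_Y+r)+12-3t$ for each cluster $Y$. If there are
several clusters then $U_Y\leqslant11(n_Y+r)$.
\end{prop}

\begin{proof}
Let $s$ be the number of lone tetrahedra in $Y$. Every block contains a
tetrahedron of type $211$, so $12k\leqslant12s+6(n_{211}-s)$. Let
$$I=(n_{211}-s)+2n_{22}+3n_{31}$$
be the number of incidences between null edges and non-lone tetrahedra
of $Y$. Since $n_{31}\geqslant t$, inequality~\eqref{cluster:eq} gives
$$U_Y-11(n_Y+r)\leqslant(s+12z-5I)+12+r-8t.$$
We compute $s+12z-5I$ edge by edge. A null edge surrounded by $Y$, of
reduced degree $d\geqslant3$, meets at most $d$ lone tetrahedra, so it
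contributes at most $12-4d\leqslant0$. Around the other null edges the
tetrahedra of $Y$ form \emph{fans} bounded by outer faces, and there
are $3t/2$ fans in all. A fan has two end incidences, of type $31$, and
between them $i$ non-lone and $\sigma\leqslant i+1$ lone ones. Charging
$12$ to every fan, we obtain
\begin{equation}\label{fan:eq}
U_Y-11(n_Y+r)\leqslant12+r-5t+\sum_{\rm fans}(\sigma-5i).
\end{equation}
As $\sigma-5i\leqslant1-4i$ and $r\leqslant t/2$, this proves the first
assertion, and also the second one if $t\geqslant4$.

Suppose then that there are several clusters and $t=2$, so $r=0$. We
must show that the sum in~\eqref{fan:eq} is at most $-2$. Let
$\Delta_1,\Delta_2$ be the tetrahedra of $Y$ containing the outer
faces. By (M2) each of the three fans runs from $\Delta_1$ to
$\Delta_2$. If $\sum i\geqslant2$, the sum is at most $-5$.

If $\sum i=1$, consider $\Delta_1$, $\Delta_2$ and the blocks of the
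lone tetrahedra in the two fans with $i=0$. The boundary of their union
consists of the outer faces, which form a cycle, and of the first and
last small faces of the third fan. The latter two thus have the same
boundary. If that fan had $\sigma=2$, its four small faces would all
have the same boundary by Lemma~\ref{torus:lem}, against (M3). So the
sum is at most $1+1-4$.

Finally we exclude $\sum i=0$. The small faces of $\Delta_1$ have a
common height, and so do those of $\Delta_2$, whereas a lone
tetrahedron changes the height. So $\sigma$ is the same for all three
fans. If $\sigma=0$, the corners of $\Delta_1,\Delta_2$ opposite the
outer faces form a closed surface in the vertex link, which is
impossible with one vertex. If $\sigma=1$, then by
Lemma~\ref{torus:lem} the complex $\Delta_1\cup\Delta_2$ has eight
faces and at most six edges, so its Euler characteristic is at least
$1$. Each of the three blocks $Z$ adds $-\chi(Z^*)\geqslant0$ to it.
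This contradicts $\chi(|Y|)\leqslant r=0$.
\end{proof}

\paragraph{Conclusion}
We can now establish the result stated at the beginning of the section.

\begin{proof}[Proof of Theorem~\ref{average:thm}]
If the triangulation is exceptional, \eqref{cluster:eq} gives
$U\leqslant\nu(n-3)+48$, which implies all three assertions.

If there are no null edges, \eqref{cluster:eq} gives
$U\leqslant\nu n+24$. For odd $|G|$ it suffices to improve this to
$10n+18$. Suppose some tetrahedron $\Delta$ is not a cut vertex of the
dual graph and carries no loop. Fix a spanning tree of the other
tetrahedra, and for each $\varphi$ attach $\Delta$ to it through a face
$f$ with $\ell(f)=\ell(\Delta)$. By Lemma~\ref{four:lem} the
contribution of $\ell(\Delta)-2\ell(f)$ to $U$ is now at most $-20$,
instead of $22-36$, so we gain $6$. If there is no such $\Delta$, every
tetrahedron has two faces as in Lemma~\ref{torus:lem}, so its labels
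form a parallelogram. Then we gain $2n\geqslant6$ by
Lemma~\ref{four:lem}.

In the remaining case, Proposition~\ref{cluster:prop}
and~\eqref{sum:eq} give $U\leqslant11n+12$. They even give
$U\leqslant11n+6$ unless one cluster is the whole triangulation. So
assume that this happens, that $|G|$ is odd, and that $n\geqslant10$
and $U\geqslant12n$. We must show that $|G|=3$. By~\eqref{cluster:eq}
we have $R+2n_{1111}\leqslant0$, where
$$R=12n_{211}+12n_{22}+18n_{31}-12k-12z-12
\geqslant6I-12z-12\geqslant6z-12.$$
The null faces pair up the tetrahedra of type $31$, so $R$ is a
multiple of $12$. Hence $R=0$, $n_{1111}=0$ and $z\leqslant2$. If $z=1$
then $I\leqslant4$ and $n\leqslant s+I\leqslant8$, which is false. So
$z=2$ and both inequalities above are equalities. Thus every block is a
cycle of one or two tetrahedra of type $211$, and blocks exist because
$I=6$.

Going around such a cycle permutes its three labels by a translation of
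$G$. Suppose this translation is trivial, and let $ABCD$ be a
tetrahedron of the block with $AB$ null. If it is alone, $CD$ has
degree $1$. If the second tetrahedron repeats the label of $A$, then
$CD$ has degree $2$. If it repeats that of $C$, say, then $AD=BD$. All
this is excluded by (M1) and (M2). So the labels of every block form a
coset of a subgroup of order $3$. The other tetrahedra have two labels
and the cluster is connected, so all edge classes lie in one subgroup
of order $3$. Since they generate $G$, we are done.
\end{proof}

\section{Complexity \emph{vs.} the crossing number}

We now combine the previous estimates, first for the double cover and
then for the link itself.

\paragraph{The double cover}
Rational homology spheres that are irreducible and have complexity at
most $2$ satisfy $|H_1|\leqslant8$, see~\cite{Ma}. So
Theorem~\ref{average:thm} applies to the double cover of any basic link
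with $N\geqslant9$.

\begin{thm}\label{cover:thm}
Let $L$ be a basic link with $N\geqslant9$ crossings and double cover
$V$. Then $15N\leqslant22c(V)+48$. If $L$ is a knot then
$8N\leqslant11c(V)+15$, and $2N<3c(V)$ provided $c(V)\geqslant10$.
\end{thm}

\begin{proof}
Choose two characters of the odd part of $H_1(V)$ uniformly and
independently, and let $G$ be the quotient of $H_1(V)$ by their common
kernel. An element of odd order $u$ dies in $G$ with probability
$u^{-2}$. If $h_\gamma$ has order $o$, then by Lemmas~\ref{mean:lem}
and~\ref{order:lem} the average of $\matE B(\varphi(h_\gamma))$ over
these choices is $\frac16(1-o^{-2})\geqslant\frac5{32}$.
Proposition~\ref{lower:prop} thus gives an admissible $G$ with
$U\geqslant\frac{15}2N$, and we apply Theorem~\ref{average:thm}.

For a knot $|H_1(V)|$ is odd. Let $G$ be its image under the two
characters of Lemma~\ref{two:lem}. We may assume $|G|>3$: otherwise one
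character detects all the $h_\gamma$, and we can replace the other by
any character which is not a multiple of it. Now
Proposition~\ref{lower:prop} and Lemma~\ref{mean:lem} give
$U\geqslant8N$, and we apply Theorem~\ref{average:thm} again.
\end{proof}

The next fact slightly refines~\cite[Proposition 5.2]{PP}.

\begin{lemma}\label{lift:lem}
For a basic link $L$ one has $c(V)\leqslant2c(L)$. If $L$ is not a knot
then $c(V)\leqslant2c(L)-2$.
\end{lemma}

\begin{proof}
A triangulation of $(S^3,L)$ with $c(L)$ tetrahedra lifts to one of $V$
with $2c(L)$ tetrahedra. If $L$ is not a knot, there are at least two
vertices. Some tetrahedron then has three faces each containing
distinct vertices, and one of these faces is glued to another
tetrahedron. So there is an edge with distinct ends lying in two
distinct tetrahedra. Deleting the corresponding region from the dual
spine merges two distinct complementary balls and destroys at least two
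vertices of the spine.
\end{proof}

\paragraph{The sharp bound}
We are ready for our main result.

\begin{thm}\label{main:thm}
Every alternating link $L\subset S^3$ satisfies
$$c(L)\geqslant\tfrac13\crn(L).$$
Equality holds if and only if $L$ is obtained from trefoils and unknots
by connected sums and split unions.
\end{thm}

\begin{proof}
Cutting a reduced alternating diagram along circles that meet it in $0$
or $2$ points expresses $L$ through basic links and unknots. The
crossing number is additive under this decomposition, and so is $c$ by
property (1). The trefoil has complexity $1$, by property (2)
and~\cite{LS}. So it suffices to prove that a basic link with
$N\geqslant3c$, where $c=c(L)\geqslant1$, is a trefoil.

Suppose $c\geqslant5$, and apply Theorem~\ref{cover:thm} and
Lemma~\ref{lift:lem}. If $L$ is not a knot we get
$45c\leqslant15N\leqslant44c+4$, which is false. If $L$ is a knot then
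$120\leqslant8N\leqslant11c(V)+15$, so $c(V)\geqslant10$. Hence
$2N<3c(V)\leqslant6c$, which is false too.

So $c\leqslant4$, and we can use the censuses of small manifolds. By
Menasco~\cite{Me}, $L$ is hyperbolic or is the $(2,N)$ torus link. In
the first case its exterior has complexity at most $c-1\leqslant3$, by
the proof of~\cite[Proposition 6.1]{PP}. Orientable cusped hyperbolic
manifolds have complexity at least $2$, those of complexity at most $3$
have one cusp~\cite{CHW}, and the only knots occurring are $4_1$, $5_2$
and the non-alternating $(-2,3,7)$ pretzel knot~\cite{CDW}. Thus
$c\geqslant3$ and $N\leqslant5$, a contradiction.

In the second case $V=L(N,1)$ has complexity at most $8$, so
$c(V)=N-3$ by the census~\cite{MP}. If $c(V)\leqslant2c-2$ then
$3c\leqslant N\leqslant2c+1$, so $N=3$ and $L$ is a trefoil. Otherwise
$L$ is a knot by Lemma~\ref{lift:lem}, and by parity $N-3=2c$, so
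$N\in\{5,7,9\}$. The lifted triangulation of $V$ is then minimal. In it
the lift of $L$ is an edge, and this edge is null-homologous because a
Seifert surface lifts. But by the list of minimal spines up to
complexity $6$ in~\cite{Ma}, the only minimal triangulations of these
three lens spaces are the layered ones, whose edges represent
$1,2,\ldots,N-2$ times a generator of $\matZ/N$. This contradiction
completes the proof.
\end{proof}

\paragraph{Prime knots}
For the knots considered in~\cite[Theorem 5.5]{PP}, the two-sided
estimate now takes the following form.

\begin{thm}\label{prime:thm}
If $K\subset S^3$ is a prime alternating knot, then
$$\tfrac4{11}\crn(K)-1<c(K)<4\crn(K)+2.$$
\end{thm}

\begin{proof}
The upper bound is that of~\cite{PP}. The knot $K$ is basic. If
$\crn(K)\geqslant9$, Theorem~\ref{cover:thm} and Lemma~\ref{lift:lem}
give $8\crn(K)\leqslant22c(K)+15$. Otherwise the lower bound follows
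from Theorem~\ref{main:thm}.
\end{proof}

\end{document}
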